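# Condensate wave function and collective dynamics of bosonic polar molecules to all orders of the Born series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the condensate wave function and collective dynamics of trapped polar bosons from the microscopic $N$-body Hamiltonian, in the limit $N\to\infty$ at fixed $Na_s$ and $Na_d$. If the pair potential has no bound state or zero-energy resonance, the energy of cluster-free states converges to the dipolar Gross–Pitaevskii functional with the exact scattering length. Under a stability condition that excludes bound clusters of every size, we also prove convergence of the ground-state energy, complete condensation, and the time-dependent equation. The anisotropic couplings beyond the first Born approximation, left free in earlier variational work, vanish in this limit. The main tool is a Hardy inequality for small clusters that is uniform in $N$.

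## I. Introduction

Dipolar condensates were first made from magnetic atoms [1] and have more recently been made from polar molecules [2]. They are usually described by the pseudopotential of Yi and You [3], which treats the dipolar force in the first Born approximation (FBA). Wang [4] proposed an effective Hamiltonian with additional anisotropic couplings. Huang, Wang and Wu [5] studied the leading one, $\zeta_{0,2}$, with a modified Gaussian trial function. They found that it changes the cloud shape and breathing modes near collapse, and proposed to measure it there. Their treatment is variational, assumes the effective Hamiltonian, and leaves $\zeta_{0,2}$ undetermined.

Other work has addressed parts of this problem. Monte Carlo calculations support the Yi–You form with a dipole-dependent scattering length [6], and corrections at finite collision energy have been computed [7]. For two particles at zero energy, the anisotropic amplitude is known to equal its Born value [8,9]. This does not settle the $N$-body problem, where attraction can bind clusters.

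Rigorous derivations of Gross–Pitaevskii (GP) theory cover repulsive short-range forces [10–12], and short-range forces with a restricted attractive part [13,14]. For dipoles, Triay [15] treated potentials $N^{3\beta-1}w(N^\beta x)$ with $\beta$ slightly above $1/3$, or $\beta<2/3$ under an extra stability assumption. He also treated the dynamics for soft scalings [16]. In these regimes the coupling constant still has its Born value. The regime of Ref. [5] is $\beta=1$, where all Born orders contribute. Reichmann and Triay [17] listed the dipolar derivation as open in July 2026.

Here we treat $\beta=1$, for both statics and dynamics. The trial function of Ref. [5] is replaced by the exact condensate, and its free couplings are determined.

Section II defines the model. Section III treats the ground state and Sec. IV the collective motion. Section V summarizes the results and their limits, and the appendices contain the longer estimates.

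## II. Effective and microscopic Hamiltonians

We set $\hbar$, the mass and the radial trap frequency to one. Let $h=-\frac12\Delta+V$, with $V$ any harmonic trap. The dipolar kernel is the principal value $K(x)=-2P_2(\hat x)/|x|^3$, with $\hat K(p)=\frac{8\pi}{3}P_2(\hat p)$. Here $P_2$ is the Legendre polynomial of the cosine of the angle to the dipole axis. With $\zeta_s=Na_s$ and $\zeta_d=Na_d$, the vertex of Ref. [5] is

$$N\Gamma(p,p')=4\pi\zeta_s+\zeta_d\hat K(p-p')+\tfrac{4\pi}{3}\zeta_{0,2}\,[P_2(\hat p)+P_2(\hat p')]+\cdots. \tag{1}$$

We start instead from

$$H_N=\sum_i h_i+\sum_{i<j}w_N(x_{ij}),\qquad w_N(x)=N^2w(Nx), \tag{2}$$

where $x_{ij}=x_i-x_j$. The potential $w$ is real, even and bounded, and $w=\zeta_dK+O(|x|^{-4})$ at infinity. The scaling amounts to keeping the molecules fixed and opening the trap so that $\zeta_s$ and $\zeta_d$ stay constant.

Write $T=\sum_i(-\Delta_i)$ and $\mathcal N=\sum_{i<j}1(|x_{ij}|<1)$. We use two conditions, each for some $\eta\in(0,1)$:

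$$-\Delta+w\ge\eta(-\Delta), \tag{B}$$

$$\tfrac12T+\sum_{i<j}w(x_{ij})\ge\eta\,(T+\mathcal N)\quad\text{for every particle number}. \tag{S}$$

Condition (B) places the pair below its first shape resonance. Condition (S) implies (B). It says that no cluster binds, even if the mass is slightly raised and the core slightly lowered.

Apart from this margin, (S) is necessary for the true ground state to be a gas. A bound cluster placed beside the cloud would lower the energy by order $N^2$. Appendix E proves (S) for dipoles with a sufficiently large repulsive core. After rescaling, (S) gives

$$H_N\ge\sum_iV(x_i)+\eta\Big[T+N^2\sum_{i<j}1(|x_{ij}|<1/N)\Big]. \tag{3}$$

Under (B), the zero-energy equation $\Delta f=wf$ has an even solution $f=1-g$ with $\inf f>0$ and $g\in\dot H^1$ (Appendix A). It defines the exact scattering length,

$$4\pi\zeta_s=\lim_{R\to\infty}\int_{|x|<R}wf. \tag{4}$$

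The FBA would put $f=1$ here. At large distances, in agreement with Ref. [9],

$$\nabla g=\nabla g_\infty+o(|x|^{-2}),\qquad g_\infty=\frac{\zeta_s-\zeta_dP_2(\hat x)/3}{|x|}. \tag{5}$$

Note that $-\Delta g_\infty=\mathcal W:=4\pi\zeta_s\delta+\zeta_dK$. The limiting functional will be

$$\mathcal E[u]=\langle u,hu\rangle+\tfrac12\int\Phi_u|u|^2,\qquad\Phi_u=\mathcal W*|u|^2. \tag{6}$$

States $\Psi_N$ are normalized and symmetric, $\langle\cdot\rangle$ denotes their expectation values, and $\gamma_N^{(k)}$ their normalized density matrices. We use the quantum de Finetti theorem [18]. If $\langle h_1\rangle$ is bounded, then along a subsequence

$$\gamma_N^{(k)}\to\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\,d\mu(u) \tag{7}$$

in trace norm for all $k$. Here $\mu$ is a unique phase-invariant probability measure on the unit sphere of $L^2$.

## III. Beyond the FBA: ground-state properties

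### A. Small clusters are expensive

For a set $S$ of particles with center of mass $\bar x_S$, let $I_S=\sum_{i\in S}|x_i-\bar x_S|^2$. Define

$$M_4=\Big(\sum_{|S|=4}I_S^{-4}\Big)^{1/4},\qquad M_3=\Big(\sum_{|S|=3}(I_S+N^{-2})^{-3}\Big)^{1/3}. \tag{8}$$

Appendix B proves the operator inequalities

$$M_4\le CT,\qquad M_3\le C(\log N)^{2/3}(T+N), \tag{9}$$

with $C$ independent of $N$. Many-particle Hardy inequalities are known [19], but we have not found these ones. Since $|\nabla I_S|^2=4I_S$, we also have $|\nabla\log M_k|^2\le4M_k$ pointwise.

For $A\ge2$, call a configuration *cluster-free* if it lies in

$$G_A=\{M_4\le AN,\ M_3\le N^{3/2}\}.$$

If a ball of radius $s$ holds $n$ particles, then $M_4^4\ge\binom n4(4s^2)^{-4}$. Hence on $G_A$

$$n\le3+CANs^2. \tag{10}$$

For large $N$, the bound on $M_3$ also forbids three particles in a ball of radius $r_N=\frac12N^{-3/4}$.

To localize onto $G_A$, let $\tau(t)$ rise linearly from $0$ at $t=\frac12$ to $1$ at $t=1$ and be constant elsewhere. Set

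$$\vartheta=\frac\pi2\max\left\{\tau\Big(\frac{\log(M_4/N)}{\log A}\Big),\ \tau\Big(\frac{2\log(M_3/N)}{\log N}\Big)\right\}.$$

Then $\cos\vartheta$ vanishes outside $G_A$, and Eq. (9) gives

$$N\sin^2\vartheta+|\nabla\vartheta|^2\le C\big[(\log A)^{-2}+(\log N)^{-1}\big](T+N). \tag{11}$$

With $\Psi_c=\Psi\cos\vartheta$ and $\Psi_s=\Psi\sin\vartheta$, the standard localization identity is

$$\langle H_N\rangle=\langle\Psi_c,H_N\Psi_c\rangle+\langle\Psi_s,H_N\Psi_s\rangle-\tfrac12\langle|\nabla\vartheta|^2\rangle. \tag{12}$$

### B. The exact energy functional

**Theorem 1.** *Assume (B) and fix $A$.*

*(i) Suppose $\Psi_N$ vanishes outside $G_A$ and $\langle H_N\rangle\le CN$. Then $\langle h_1\rangle$ is bounded, and along any subsequence satisfying (7),*

$$\liminf\frac{\langle H_N\rangle}{N}\ge\int\mathcal E[u]\,d\mu(u). \tag{13}$$

*(ii) Let $u$ be normalized, with $\langle u,hu\rangle<\infty$ and $A\ge C(1+\|\nabla u\|^4)$. Then there are states vanishing outside $G_A$ with $\gamma_N^{(1)}\to|u\rangle\langle u|$ and $\langle H_N\rangle/N\to\mathcal E[u]$.*

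Part (ii) is proved in Appendix C. We prove (i) in four steps.

*Completing the square.* The field $y=\nabla f/f$ satisfies $\nabla\cdot y+|y|^2=w$ and $|y|\le C(1+|x|)^{-2}$. Let $\chi$ be a smooth radial cutoff, equal to one for $|x|\le\ell/2$ and zero for $|x|\ge\ell$, with $\ell<1$. Put

$$y_N(x)=Ny(Nx),\qquad Y=\sum_{j>1}(\chi y_N)(x_{1j}).$$

Integration by parts gives the exact identity

$$\frac{2\langle H_N\rangle}{N}=\|(\nabla_1-Y)\Psi_N\|^2+2\langle V(x_1)\rangle+\frac{N-1}{N}\langle W_{\ell,N}(x_{12})\rangle-\langle R\rangle, \tag{14}$$

where

$$R=\sum_{j\ne k}(\chi y_N)(x_{1j})\cdot(\chi y_N)(x_{1k}),$$

$$W_{\ell,N}=N\big[(1-\chi)w_N-\nabla\chi\cdot y_N+\chi(1-\chi)|y_N|^2\big].$$

By Eq. (5), $W_{\ell,N}$ converges uniformly to the bounded function

$$W_\ell=\zeta_d(1-\chi)K+\nabla\chi\cdot\nabla g_\infty=\mathcal W+\nabla\cdot(\chi\nabla g_\infty). \tag{15}$$

*The three-body term.* Fix $x_2,\dots,x_N$ obeying (10), and let $n_s(x)$ count those within distance $s$ of $x$. We have

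$$|\chi y_N(x)|\le C\sum_s\frac{1(|x|<s)}{Ns^2},$$

with $s$ running over powers of two in $[1/N,2\ell]$. On $G_A$, two neighbors cannot both lie within $r_N$ of $x_1$. Therefore

$$|R|\le C\sum_{s'\ge r_N}\sum_{s\le s'}s\Big(A+\frac1{Ns'^2}\Big)\frac{n_s(x_1)}{Ns^3}.$$

By (10), the Newton potential of $n_s/(Ns^3)$ is everywhere at most

$$\frac CN\sum_j\frac1{|x-x_j|+s}\le C\sum_{t\ge1/N}\frac{\min(N,\,3+CANt^2)}{Nt}\le C\sqrt A,$$

with $t$ again dyadic. A potential $U\ge0$ whose Newton potential is bounded by $\kappa$ satisfies $U\le\kappa(-\Delta)$, by Schur's test for $U^{1/2}(-\Delta)^{-1}U^{1/2}$. Summing over scales gives

$$\langle|R|\rangle\le C\sqrt A\,(A\ell+N^{-1/4})\,\|\nabla_1\Psi_N\|^2. \tag{16}$$

*The kinetic bound.* The potential $w/(1-\eta/2)$ also satisfies (B). Apply (14) and (16) to it, with $\ell$ small and fixed. This yields

$$2\langle H_N\rangle/N\ge2\langle V(x_1)\rangle+\tfrac\eta4\|\nabla_1\Psi_N\|^2-C_A.$$

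Thus $\langle h_1\rangle$ is bounded, and $\int\langle u,hu\rangle\,d\mu<\infty$ by Fatou's lemma.

*The limit.* For a ball $B$ of radius $s$, Eqs. (7) and (10) give $\int(\int_B|u|^2)^k d\mu\le(CAs^2)^k$ for every $k$. Hence, for almost every $u$, $\int_B|u|^2\le CAs^2$ for all balls.

The convolution of $|u|^2$ with $s^{-2}1(|x|<s)$ then has supremum at most $CA$ and integral at most $Cs$. Its $L^3$ norm is thus at most $CA^{2/3}s^{1/3}$. Sum over dyadic $s\le2\ell$ and use (15) with the Sobolev inequality:

$$\Big|\int|u|^2\,(W_\ell-\mathcal W)*|u|^2\Big|\le CA^{2/3}\ell^{1/3}\|\nabla u\|^2. \tag{17}$$

Finally, let $\Pi$ project $x_1$ onto finitely many elements of a basis of smooth, compactly supported functions. Since $\|Y\|_{L^{6/5}(dx_1)}\le C\ell^{1/2}$, the Sobolev inequality gives

$$\|(\nabla_1-Y)\Psi_N\|\ge\|\Pi\nabla_1\Psi_N\|-C_\Pi\,\ell^{1/2}\|\nabla_1\Psi_N\|.$$

By (7), $\|\Pi\nabla_1\Psi_N\|^2\to\int\|\Pi\nabla u\|^2d\mu$. In (14), take $N\to\infty$, then $\ell\to0$, then $\Pi\to1$, using Fatou's lemma for $V$. This proves (13). ∎

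### C. The true ground state

**Theorem 2.** *Assume (S). Then $\hat{\mathcal W}\ge0$, and (13) holds for all states with $\langle H_N\rangle\le CN$. The ground-state energy satisfies $E_N/N\to\min\mathcal E$. Every sequence with energy $E_N+o(N)$ condenses completely into the minimizer $u_*$:*

$$\gamma_N^{(1)}\to|u_*\rangle\langle u_*|.$$

We use a known fact [15,20]. If $\hat{\mathcal W}$ takes negative values, $\mathcal E$ is unbounded below. Otherwise it has a minimizer, unique up to phase. Since $H_N\ge0$, Theorem 1(ii) gives $\mathcal E\ge0$, and so $\hat{\mathcal W}\ge0$.

Now let $\langle H_N\rangle\le CN$. Equation (3) gives $\langle T\rangle\le CN$ and allows us to drop $\Psi_s$ in (12). Apply Theorem 1(i) to the normalized $\Psi_c$, and call its limiting measure $\mu_A$. With $\epsilon_A=C/\log^2A$, Eq. (11) gives

$$\liminf\langle H_N\rangle/N\ge(1-\epsilon_A)\int\mathcal E\,d\mu_A-\epsilon_A.$$

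The functional $\mathcal E$ is lower semicontinuous on $L^2$ with compact sublevel sets, so the measures $\mu_A$ are tight. By (11), their density matrices tend to those of $\mu$ as $A\to\infty$. Uniqueness in (7) gives $\mu_A\to\mu$, and (13) follows.

Theorem 1(ii) supplies the matching upper bound. For an approximate ground state, $\mu$ is therefore concentrated on the phases of $u_*$. ∎

We can now compare with Eq. (1). For a Gaussian, the interaction energy of Refs. [4,5] is proportional to

$$\zeta_s+\tfrac23(\zeta_d+\zeta_{0,2})\kappa+c\,\zeta_{2,2}\kappa^2,$$

where $c\neq0$ and $\kappa\in(-\frac12,1)$ is fixed by the aspect ratio. Theorem 1 gives $\zeta_s+\frac23\zeta_d\kappa$. Agreement for all aspect ratios requires

$$\zeta_{0,2}=\zeta_{2,2}=0.$$

All higher Born orders are contained in Eq. (4). This conclusion needs only (B), so it also applies when $\zeta_s<\zeta_d/3$, the collapse-prone regime emphasized in Ref. [5].

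## IV. Beyond the FBA: elementary excitations

Breathing modes are measured by perturbing the trap and following the cloud. We therefore study the exact evolution $e^{-itH_N}\Psi_N$.

**Theorem 3.** *Assume (S). Let $u_t$, $0\le t\le t_*$, be a normalized solution of*

$$i\partial_tu=(h+\Phi_u)u \tag{18}$$

*that is continuous with values in the domain of $h$. Suppose that initially $\gamma_N^{(1)}\to|u_0\rangle\langle u_0|$ and $\langle H_N\rangle/N\to\mathcal E[u_0]$. Then $\gamma_N^{(1)}(t)\to|u_t\rangle\langle u_t|$ for every $t\le t_*$.*

The Cauchy problem for (18) is treated in Ref. [21]. Our proof borrows from Refs. [11,12] the idea of dressing observables with pair correlations, and uses Pickl's square-root weight [12].

Energy conservation, Eq. (3) and Eq. (E2) below give, uniformly in time,

$$\langle h_1\rangle\le C,\qquad\langle1(|x_{12}|<L/N)\rangle\le C_LN^{-3}. \tag{19}$$

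*Dressed amplitudes.* Fix $k$ and a real, even $\tilde g\in C_c^\infty$ close to $g$ in $\dot H^1$. With $X=(x_{k+1},\dots,x_N)$ and $\phi=u_t^{\otimes k}$, define

$$\Theta(X)=\int\bar\phi\,F\,\Psi\,dx_1\cdots dx_k,\qquad F=1-\sum_{i\le k<j}\tilde g(Nx_{ij}).$$

Uniformly in $X$, the function $(F-1)\phi$ has norm $O(N^{-1/2})$ in the first $k$ variables. Consequently

$$\|\Theta\|^2=m_k(t)+o(1),\qquad m_k=\langle\phi,\gamma_N^{(k)}\phi\rangle.$$

Also $|\Theta(X)|^2\le4\varrho(X)$ for large $N$, where $\varrho$ is the probability density of $X$.

By density we may take $\Psi$ in the domain of $H_N$. Differentiation gives

$$i\partial_t\Theta=H'\Theta+\sum_{i\le k}\int\bar\phi\Big[\sum_{j>k}\tilde w_N(x_{ij})-\Phi_u(x_i)\Big]\Psi+\mathcal R. \tag{20}$$

Here $H'$ is the Hamiltonian of the last $N-k$ particles, which drops out of $\partial_t\|\Theta\|^2$. Appendix D shows that $\langle\Theta,\mathcal R\rangle=o(1)$. The potential $\tilde w_N=N^2\tilde w(N\cdot)$ is built from

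$$\tilde w=\Delta\tilde g+w(1-\tilde g)=(-\Delta+w)(g-\tilde g),$$

so $\|\tilde w\|_{\dot H^{-1}}\le C\|g-\tilde g\|_{\dot H^1}$.

*Smoothing the interaction.* Let $\mathcal W_\Lambda$ be $\mathcal W$ with momenta above $\Lambda$ removed. Set

$$q=N\tilde w_N-\mathcal W_\Lambda,\qquad U_X(x)=N^{-1}\sum_{j>k}q(x-x_j).$$

Multiplication by $u_t$ is bounded on $H^1$. Replacing $\tilde w_N$ by $\mathcal W_\Lambda/N$ in $\partial_t\|\Theta\|^2$ therefore costs at most $C_k$ times the square root of

$$\int\varrho\,\|U_X\|_{H^{-1}}^2dX\le\frac{\|q\|_{H^{-1}}^2}{N}+\int\frac{|\hat q(p)|^2|\hat\nu(p)|}{1+p^2}\,dp. \tag{21}$$

Here $\nu$ is the probability density of $x_{12}$. The first term on the right is at most $C\|g-\tilde g\|_{\dot H^1}^2+o(1)$, by scaling.

Since $\sqrt\nu$ is bounded in $H^1$, $\nu$ is bounded in $W^{1,3/2}$. The Hausdorff–Young inequality then bounds $\|(1+|p|)\hat\nu\|_3$. So the second term is at most $C\|\,|\hat q|^2(1+|p|)^{-3}\|_{3/2}$. By Appendix A, $\hat q$ is bounded and converges pointwise to

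$$\hat{\mathcal W}\,1(|p|>\Lambda)+\int w(g-\tilde g).$$

Letting $N\to\infty$ and then $\tilde g\to g$, we obtain

$$\limsup_N\Big|m_k(t)-m_k(0)-\int_0^tD_k(s)\,ds\Big|\le C_k\Lambda^{-1/2}. \tag{22}$$

With $\pi=|u_s\rangle\langle u_s|$, the integrand is

$$D_k=2k\,\mathrm{Im}\big\langle\pi_1\cdots\pi_k\,[\mathcal W_\Lambda(x_1-x_{k+1})-\Phi_u(x_1)]\big\rangle.$$

*Closing the estimate.* Let $b(x)=(1-x+\epsilon)^{1/2}$. Choose a polynomial $P=\sum c_kx^k$ with $b/2\le P\le2b$ and $|P'|\le1/b$ on $[0,1]$. Put $B_N=\sum c_km_k$, with $m_0=1$, and $D=\sum c_kD_k$.

Fix a time $s$, write $u=u_s$, and take any subsequence satisfying (7), with integration variable $v$. Choose the phase of $v$ so that $c=\langle u,v\rangle\ge0$, and let $\xi=v-u$. Then $B_N\to\int P(c^2)\,d\mu$, and

$$D\to2\int cP'(c^2)\,\mathrm{Im}\langle u,(\Phi_v-\Phi_u)(v-cu)\rangle\,d\mu+O_P(\Lambda^{-1/2}).$$

We used that $\Phi_v-\Phi_u$ is real, and the Hausdorff–Young bound $\|(\mathcal W-\mathcal W_\Lambda)*|v|^2\|_2\le C\Lambda^{-1/2}\|\nabla v\|^2$.

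Now $\|v-cu\|\le b(c^2)$ and $\|\xi\|\le\sqrt2\,b(c^2)$. The integrand is therefore at most

$$C\|\Phi_v-\Phi_u\|_2\le C(\|\xi\|+\|\nabla\xi\|^2).$$

Because $\hat{\mathcal W}\ge0$, $\Phi_u\in L^\infty$ and $hu\in L^2$,

$$\mathcal E[v]-\mathcal E[u]\ge\tfrac12\|\nabla\xi\|^2-C\|\xi\|.$$

Theorem 2 and conservation of both energies give $\int\mathcal E\,d\mu\le\mathcal E[u]$. Hence $\int\|\nabla\xi\|^2d\mu\le C\int\|\xi\|\,d\mu$, and

$$\limsup_N\,[D(s)-CB_N(s)]\le C_P\Lambda^{-1/2},$$

with $C$ independent of $\epsilon$.

Insert this in (22), use Fatou's lemma in time, and let $\Lambda\to\infty$. The function $\bar B=\limsup_NB_N$ then satisfies

$$\bar B(t)\le2\sqrt\epsilon+C\int_0^t\bar B(s)\,ds.$$

Since $1-x\le2P(x)$, Gronwall's lemma gives $\limsup_N[1-m_1(t)]\le4\sqrt\epsilon\,e^{Ct}$. As $\epsilon$ is arbitrary, the theorem follows. ∎

The hypotheses hold if the gas is prepared in the ground state of another harmonic trap $V'$. Indeed, applying (13) with the traps $V'\pm\epsilon V$ and $(1\pm\epsilon)V'$ shows that both trap energies converge.

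For a small change of trap, linearizing (18) about $u_*>0$ gives the mode equation

$$\omega^2\psi=L_-L_+\psi,$$

$$L_-=h+\Phi_{u_*}-\mu_*,\qquad L_+\psi=L_-\psi+2u_*\,\mathcal W*(u_*\psi),$$

where $\mu_*$ is the chemical potential. This is the usual dipolar Bogoliubov–de Gennes problem, now with the exact $\zeta_s$. With $N\to\infty$ taken before the small-amplitude limit, the breathing frequencies depend on $w$ only through $\zeta_s$ and $\zeta_d$.

## V. Conclusion

We have derived dipolar GP theory from the $N$-body problem in the regime where every Born order contributes. The only effect beyond the FBA that survives is the exact scattering length, Eq. (4). The couplings $\zeta_{0,2}$ and $\zeta_{2,2}$ vanish, so the shifts computed in Ref. [5] do not persist in this limit. For $\zeta_d=0$, the theorems also give the GP limit for short-range attractive potentials with no restriction on their depth other than (S).

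The results have the following limits:

- The potential is bounded, independent of $N$, and below its first shape resonance.
- We give no convergence rate. Finite-$N$ or finite-temperature corrections, such as those of Ref. [7], are not excluded.
- Theorem 3 concerns collective motion and does not give individual eigenvalues of $H_N$.
- We verify (S) only when the dipole length is a small fraction of the core radius. Where (S) fails, we have Theorem 1 alone, with no dynamics or lifetime estimate.

## Appendix A: The scattering solution

Since $w\in L^{6/5}\cap L^{3/2}$, condition (B) and the Lax–Milgram theorem give a unique, hence even, $g\in\dot H^1$ with $(-\Delta+w)g=w$.

The source $wf$ lies in $L^{6/5}\cap L^6$. So $g=(4\pi|x|)^{-1}*(wf)$ is $C^1$, and $g$ and $\nabla g$ vanish at infinity. Testing the equation with $(g-1)_+$ and using (B) gives $f\ge0$. Harnack's inequality then gives $\inf f>0$.

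From $|wf|\le C(1+|x|)^{-3}$ we get $|g|\le C(1+|x|)^{-1/2}$. Therefore

$$wf=\zeta_dK\,1(|x|\ge1)+r,\qquad|r|\le C(1+|x|)^{-7/2},\qquad\int r=4\pi\zeta_s.$$

The Newton potential of $r$ has gradient $\zeta_s\nabla|x|^{-1}+o(|x|^{-2})$. Outside the unit ball, that of $K\,1(|x|\ge1)$ is $-P_2/(3|x|)$ plus a multiple of $P_2/|x|^3$. This proves (5).

Below, $\int w$ denotes the limit of integrals over large balls. The transform of $K\,1(|x|\ge1)$ is $3\hat K(p)j_1(|p|)/|p|$. Hence $\hat w$ is bounded, and $\hat w(p/N)\to\int w+\zeta_d\hat K(p)$ for $p\ne0$.

Finally, the functional

$$\mathcal S[\tilde g]=\int|\nabla\tilde g|^2+\int w(1-\tilde g)^2$$

is continuous on $\dot H^1$, and $\mathcal S[g]=4\pi\zeta_s$.

## Appendix B: Proof of the cluster inequalities

For each $s\in2^{\mathbb Z}$, take the cubes $Q$ of side $2s$ with corners in $s\mathbb Z^3$. Every set of diameter at most $s$ lies in one of them. Thus, for $|S|=4$,

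$$I_S^{-4}\le C\sum_Qs_Q^{-8}\prod_{i\in S}1_Q(x_i).$$

Let $B_Q=s_Q^{-1}1_Q(-\Delta)^{-1/2}$, and let $d$ be the distance between $Q$ and $Q'$. The Hilbert–Schmidt norm of the Newton kernel between the cubes gives

$$\|B_QB_{Q'}^*\|\le C\,\frac{(ss')^{1/2}}{s+s'+d}.$$

The norm of $\sum_Q(B_Q^*B_Q)^{\otimes4}$ equals that of the operator matrix $(B_QB_{Q'}^*)^{\otimes4}$. It is therefore at most the norm of the scalar matrix $\|B_QB_{Q'}^*\|^4$.

At fixed $s'$,

$$\sum_{Q'}(s+s'+d)^{-4}\le Cs'^{-3}(s+s')^{-1}.$$

Schur's test with weights $s^{3/2}$ then bounds the matrix norm by

$$C\sup_s\sum_{s'}\frac{(ss')^{1/2}}{s+s'}<\infty.$$

We conclude that

$$I_S^{-4}\le C\prod_{i\in S}(-\Delta_i). \tag{B1}$$

The Laplacians commute, so summing over $S$ gives $M_4^4\le CT^4$. The fourth root is operator monotone, hence $M_4\le CT$.

For triples, $(I_S+N^{-2})^{-3}$ is bounded by a constant plus the analogous cube sum, with weight $s^{-6}$ and $1/N\le s\le1$. Replace $-\Delta$ by $1-\Delta$, which adds a factor $e^{-d}$ to the kernel bound. Now

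$$\sum_{Q'}e^{-d}(s+s'+d)^{-3}\le Cs'^{-3}\log N,$$

and there are $O(\log N)$ scales. The same test gives $M_3^3\le C(\log N)^2(T+N)^3$. Taking the cube root completes the proof of (9).

## Appendix C: Trial states

By approximation and a diagonal argument, it suffices to take $u\in C_c^\infty$ and a real, even $\tilde g\in C_c^\infty$ close to $g$. Set

$$\Psi=(1-J)u^{\otimes N},\qquad J=\sum_{i<j}\tilde g(Nx_{ij}).$$

Let $\mathbb E$ denote expectation for independent particles with density $|u|^2$, and let $J'=J-\tilde g(Nx_{12})$. Each distinct pair factor costs a volume $O(N^{-3})$. Counting terms gives

$$\mathbb E[J^2\,|\,x_1]\le C/N,\qquad\mathbb E[\,|J'|+J'^2\,|\,x_1,x_2]\le C/N,$$

$$\mathbb E[\,|\nabla_1J|\,|\,x_1]\le C/N,\qquad\mathbb E|\nabla_1J|^2\to\int|\nabla\tilde g|^2\int|u|^4.$$

In particular, $\|\Psi-u^{\otimes N}\|\to0$.

Since $N\mathbb E|w_N(x_{12})|=O(\log N)$, the term $J'$ may be dropped from the interaction of particles 1 and 2. The limit of $\hat w(p/N)$ in Appendix A then gives

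$$\langle H_N\rangle/N\to\mathcal E[u]+\tfrac12\big(\mathcal S[\tilde g]-4\pi\zeta_s\big)\int|u|^4.$$

The last term vanishes as $\tilde g\to g$.

It remains to multiply by $\cos\vartheta$. We claim that, given $x_1$ and $x_2$, the event $\vartheta>0$ has probability $O(N^{-c})$, uniformly, for some $c>0$. The event requires $M_3^3>N^{15/4}$ or $M_4^4>A^2N^4$. We estimate the contributions to these sums in three groups.

1. Except with probability $O(N^{-1/5})$, no third particle is within $N^{-2/5}$ of $x_1$. On that event, sets containing both 1 and 2 contribute $O(N^{17/5})$ to $M_3^3$, and $O(N^{14/5})$ in the mean to $M_4^4$.
2. The other triples contribute $O(N^3\log N)$ in the mean. Quadruples containing exactly one of 1 and 2 contribute $O(N^3)$ in the mean.
3. By (B1), the remaining quadruples have mean sum at most $CN^4\|\nabla u\|^8\le A^2N^4/4$. Split each summand at height $N^{1/4}$. The bounded parts have total variance $O(N^{15/2})$, and the excess has mean $O(N^{4-1/32})$.

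The inequalities of Markov and Chebyshev prove the claim.

It follows that $\|\Psi_s\|\to0$, and that the interaction energy of $\Psi_s$ is $O(N^{1-c'}\log N)$ for some $c'>0$. Moreover,

$$|\nabla\vartheta|^2\le CAN\,1(\vartheta>0)+CM_3/\log^2N,$$

whose expectation is $o(N)$ by the claim and Eq. (9). Equation (12) now gives

$$\langle\Psi_c,H_N\Psi_c\rangle\le\langle\Psi,H_N\Psi\rangle+o(N).$$

Together with part (i), this proves Theorem 1(ii).

## Appendix D: The remainder in Eq. (20)

Let $i,i'\le k<j,j'$. Let $e$ run over pairs containing an index at most $k$, and $e'$ over pairs $(i,j)$. Then $\mathcal R$ is the integral over $x_1,\dots,x_k$ of

$$(1-F)\sum_i\Phi_u(x_i)\bar\phi\Psi-\sum_i(\nabla_iF\cdot\nabla_i\bar\phi)\Psi+\bar\phi\sum_j\nabla_j\cdot(\Psi\nabla_jF)$$

$$+\ \bar\phi\sum_{i<i'}w_N(x_{ii'})\Psi-\bar\phi\sum_{e\ne e'}w_N(x_e)\,\tilde g(Nx_{e'})\Psi.$$

We pair the five terms with $\Theta$. Constants may depend on $k$ and $\tilde g$. By (19), restricting $\Psi$ to the support of one factor $\tilde g(Nx_{ij})$ leaves a norm $O(N^{-3/2})$.

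1. The first term is $O(N^{-1/2})$, because $\Phi_u$ is bounded.
2. Since $\nabla u\in L^6$, its $L^2$ norm on a ball of radius $C/N$ is $O(N^{-1})$. The second term has $O(N)$ summands of size $N\cdot N^{-1}\cdot N^{-3/2}$, so it is $O(N^{-1/2})$.
3. In the third term, move $\nabla_j$ onto $\Theta$. The norm of $\phi\nabla_jF$ in the first $k$ variables is $O(N^{-1/2})$, so $\|\nabla_j\Theta\|\le C$. The sum is $O(N\cdot N^{-1/2}\cdot N^{-3/2})=O(N^{-1})$.
4. The fourth term is $O(N^{-1/2})$, by $\|w_N\|_{6/5}=O(N^{-1/2})$ and the Sobolev inequality.
5. The fifth term has $O(N^2)$ summands. Each is at most $CN^{-3/2}\|w_N(x_e)\tilde g(Nx_{e'})\phi\Theta\|$, so it suffices to show that this norm is $o(N^{-1/2})$.

For the last point, let $e'=(i,j)$. If $e$ contains an index $i'\ne i$, integrate over $x_{i'}$ and then $x_i$. Since $\|w_N\|_2^2=O(N)$, the squared norm is $O(N^{-2})$.

Otherwise $e=(i,j')$ with $j'\ne j$. Using $|\Theta|^2\le4\varrho$, the squared norm is at most $CN\langle(1+N|x_{12}|)^{-6}\rangle$. Split this expectation at $|x_{12}|=L/N$. Equation (19) and Hardy's inequality bound it by $C_LN^{-3}+CL^{-4}N^{-2}$. Since $L$ is arbitrary, it is $o(N^{-2})$, as required.

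All these bounds are uniform for $t\le t_*$.

## Appendix E: Pair counting and stable dipolar potentials

We work in unscaled variables. Let $t_i\le\tau_i$ be the distances from $x_i$ to its two nearest neighbors, and let $j(i)$ be the nearest one.

We use a simple form of Dyson's lemma [22]. Suppose $0\le U_j\le1$ and $\int U_j(r)r^2dr\le3$, where $U_j$ may depend on all positions except $x_i$. Then

$$U_{j(i)}(t_i)\le C[-\Delta_i+1(t_i<1)]. \tag{E1}$$

Indeed, on a ray of length $b$ from $x_j$ within its Voronoi cell, Cauchy–Schwarz gives, for $1\le r\le b$,

$$|\psi(r)|^2\le C\int_0^b\big(|\psi'|^2+1(s<1)|\psi|^2\big)s^2ds.$$

Integrating against $U_j(r)r^2$ and over directions proves (E1).

Next, divide space into cubes of diameter less than one. Let $n_Q$ count the particles in $Q$ with $t_i<L$. Then

$$\sum_{i<j}1(|x_{ij}|<L)\le C_L\sum_Qn_Q^2\le C_L\Big[2\mathcal N+\sum_i1(t_i<L)\Big]\le C_L'(T+\mathcal N). \tag{E2}$$

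We now prove that, with a universal constant $C_*$,

$$\pm\sum_{i<j}K(x_{ij})\,1(|x_{ij}|\ge1)\le C_*(T+\mathcal N). \tag{E3}$$

This gives (S) for $w=v+\zeta_dK\,1(|x|\ge1)$ whenever $v\ge v_0\,1(|x|<1)$ and $C_*|\zeta_d|<\min(\frac12,v_0)$. Rescaling lengths makes $\zeta_d$ as large as desired, so only its ratio to the core radius is restricted.

We may assume there are at least three particles. Let $\sigma_i$ be the distance from $x_{j(i)}$ to its nearest neighbor other than $i$. A bar denotes the maximum with one.

*Second neighbors.* We first show that

$$\sum_i\bar\tau_i^{-3}\le C\mathcal N+C\sum_m\bar\sigma_m^{-3}\,1(t_m<2\sigma_m)\le C(T+\mathcal N). \tag{E4}$$

The last inequality is (E1). At most $2\mathcal N$ particles have $\tau_i<1$.

For any other $i$, follow the chain $i\to j(i)\to\cdots$ to the first $m$ with $t_m<2\sigma_m$. At each earlier step the nearest-neighbor distance at least halves. Hence $|x_i-x_m|\le2\tau_i$.

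Also $\sigma_m\le2\tau_i$. If $m=i$, this is the triangle inequality. Otherwise $j(m)\ne i$, and $\sigma_m\le|x_{j(m)}-x_i|\le2t_i$.

Consider the particles assigned to $m$ with $s\le\tau_i<2s$. They lie within $4s$ of $x_m$, and an open ball of radius $s/2$ holds at most two of them. Their number is thus bounded by a universal constant. Summing over dyadic $s\ge\bar\sigma_m/4$ proves (E4).

*Smearing.* Following Onsager [23], spread particle $i$ uniformly over a ball of radius $\bar\tau_i/4$. The operators $\pm K+\frac{8\pi}{3}\delta$ are positive and bounded on $L^2$.

Disjoint balls interact exactly by $\pm K(x_{ij})$, by the mean-value property. Self-energies and the energies of overlapping balls are bounded by $C(\bar\tau_i^{-3}+\bar\tau_j^{-3})$. Pairs closer than one contribute at most $C\mathcal N$.

Suppose two balls overlap and $|x_{ij}|\ge1$. Since $|\tau_i-\tau_j|\le|x_{ij}|$, we get $|x_{ij}|<\frac23\min(\tau_i,\tau_j)$. The particles are therefore mutual nearest neighbors, and each particle is in at most one such pair.

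Positivity and (E4) thus reduce (E3) to bounding the sum of $\pm K(x_{ij})$ over these overlapping pairs. We may replace that sum by

$$\pm\tfrac12\sum_iK(x_i-x_{j(i)})\,1(1\le t_i<\sigma_i/2).$$

An index counted in only one of the two sums has $t_i\ge\bar\tau_i/4$, so the difference is again controlled by (E4).

*Isolated pairs.* With the other particles fixed, the $i$th term is supported on disjoint spherical shells, each inside a Voronoi cell. On these shells $K=\Delta P_2/(3r)$. Angular integration by parts gives

$$\Big|\int K|\psi|^2\Big|\le\int\big(|\nabla\psi|^2+r^{-4}|\psi|^2\big).$$

Equation (E1) bounds the last term. This proves (E3).
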